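\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Path-by-Path Regularisation of the 2D Euler Equations by Fractional Transport Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
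\maketitle

\begin{abstract}
We perturb the 2D Euler equations by an incompressible Kraichnan field of spatial regularity $\gamma$ which is, in time, a fractional Brownian motion with Hurst parameter $H\in[1/2,1)$. If $0<\gamma<\frac{1-H}{2H}$, almost every realisation of the noise makes the equations well posed for \emph{all} $L^2$ vorticities and forces at once. The inviscid limit exists, is the unique mild solution and is locally Lipschitz in the data. An analogous theorem holds for the inviscid SQG equation. Earlier uniqueness results for these equations with Kraichnan noise, starting with \cite{CM}, require $H=1/2$ and adapted solutions. The main step is an almost sure gain of any number of derivatives less than $\frac1{2H}-\gamma$ for the linear equation. This holds in the whole range $0<\gamma<\frac1{2H}$ below the uniqueness threshold of Matsuda and Mayorcas \cite{MM}.

\medskip
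\noindent{\sc Keywords and phrases.} Euler equations, fractional Brownian motion, Kraichnan noise, inviscid limit, regularisation by noise.

\noindent{\sc MSC 2020.} 60H50, 60G22, 35Q31, 60H15.
\end{abstract}

\tableofcontents

\section{Introduction}
We study the 2D Euler ($\kappa=0$) and Navier--Stokes ($\kappa>0$) equations with transport noise,
\begin{equation}\label{eq:main}
\mathrm d\omega+u\cdot\nabla\omega\dd t+\mathrm dW\cdot\nabla\omega=(\kappa\Delta\omega+f)\dd t,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
on the torus. The noise is the fractional Kraichnan field
\[
W_t(x)=\sum_\iota\sigma_\iota(x)B^\iota_t,\qquad x\in\T^d=(\mathbb R/2\pi\mathbb Z)^d .
\]
The $B^\iota$ are independent fractional Brownian motions (fBm) with Hurst parameter $H\in[1/2,1)$. The $\sigma_\iota$ enumerate the fields $|k|^{-d/2-\gamma}a\cos(k\cdot x)$ and $|k|^{-d/2-\gamma}a\sin(k\cdot x)$, where $k\in\mathbb Z^d\setminus\{0\}$ and $a$ runs over an orthonormal basis of $k^\perp$. Thus $W$ is divergence free and H\"older continuous in space of every order below $\gamma$. Throughout,
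\[
0<\gamma<\frac1{2H},\qquad \beta:=\frac1{2H}-\gamma .
\]

Without noise, the Euler equations in the plane have non-unique solutions with vorticity in $L^p$, $p<\infty$. This is due to Vishik \cite{Vi} with a force and to Choi \cite{Ch} without one. Vanishing viscosity does not provide a stable selection either \cite{ACM}. Coghi and Maurelli \cite{CM} discovered that Kraichnan noise with $H=1/2$ restores pathwise uniqueness. Extensions and related results are in \cite{GL,BGM,BG,GLP,LT}. These works rest on It\^o calculus. They need noise that is white in time, they concern adapted solutions, and the exceptional null set depends on the data. Young and rough path methods are free of these restrictions \cite{GLN,RT}, but they ask for several derivatives of $\sigma_\iota$ and give uniqueness in Yudovich's class, where it also holds without noise.

Matsuda and Mayorcas \cite{MM} proved pathwise uniqueness for the elliptic equation $\mathrm dX=\sigma(X)\dd B^H$, $H\ge1/2$, when $\sigma$ is H\"older of order greater than $\frac1{2H}$. Their motivating application was to admit irregular coefficients in fluid equations with fractional transport noise. We show that on the other side of their threshold this noise acts, realisation by realisation, much like a dissipation $(-\Delta)^\beta$. When $\beta>1/2$ the effect is strong enough to make the Euler equations well posed.

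\subsection{Main Results}
We work on the time interval $[0,1]$. The same proofs apply to any bounded interval and any non-zero multiple of $W$. For $\kappa\in(0,1]$, let $U^\kappa_{s,t}$ be the solution operator from time $s$ to time $t$ of
\begin{equation}\label{eq:lin}
\mathrm d\theta+\mathrm dW\cdot\nabla\theta=\kappa\Delta\theta\dd t .
\end{equation}
It is the limit of the classical operators for smooth approximations of $W$, see Sec.~\ref{sec:visc} and Sec.~\ref{sec:bm}.

\begin{theorem}[Path-by-Path Smoothing]\label{thm:lin}
Let $d\ge2$ and $0<b<\beta$. There is a random variable $\Xi$ with all moments finite such that the following hold almost surely.
\begin{enumerate}
\item[(i)] As $\kappa\to0$, $U^\kappa_{s,t}$ converges in the weak operator topology of $L^2$, uniformly in $0\le s\le t\le1$, to a limit $U^0_{s,t}$.
\item[(ii)] For all $\kappa\in[0,1]$ and all $\theta_0,F,G$, the function $\theta_t=U^\kappa_{0,t}\theta_0+\int_0^tU^\kappa_{s,t}(F_s+G_s)\dd s$ satisfies
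\begin{equation}\label{eq:smooth}
\sup_{t\le1}\|\theta_t\|_{L^2}+\|\theta\|_{L^2_tH^b}\le\Xi\big(\|\theta_0\|_{L^2}+\|F\|_{L^1_tL^2}+\|G\|_{L^2_tH^{-b}}\big).
\end{equation}
\end{enumerate}
\end{theorem}

Here $G$ is first taken in $L^2_tL^2$, and \eqref{eq:smooth} extends the integral to $G\in L^2_tH^{-b}$. A \emph{mild solution} of \eqref{eq:main} is a function such that
\[
\omega_t=U^\kappa_{0,t}\omega_0+\int_0^tU^\kappa_{s,t}\big(f_s-\dv(u_s\omega_s)\big)\dd s,\qquad t\in[0,1].
\]
We treat two models on $\T^2$, each with its own space $E$ of data:
\[
\begin{array}{llll}
\text{Euler:}&u=\nabla^\perp\Delta^{-1}\omega,&E=L^2,&1/2<b<\beta,\\[2pt]
\text{SQG:}&u=\nabla^\perp(-\Delta)^{-1/2}\omega,&E=L^\infty,&1/\sqrt2<b<\beta .
\end{array}
\]
The inverses annihilate constants. For Euler, such a $b$ exists exactly when $\gamma<\frac{1-H}{2H}$, so every $H\in[1/2,1)$ is covered.

\begin{theorem}[Path-by-Path Well-Posedness]\label{thm:main}
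For either model there is one event of probability one on which the following hold for all $\omega_0\in E$ and all $f\in L^1_tE$.
\begin{enumerate}
\item[(i)] For every $\kappa\in[0,1]$ there is exactly one mild solution $\omega^\kappa\in L^\infty_tE\cap L^2_tH^b$.
\item[(ii)] As $\kappa\to0$, $\omega^\kappa\to\omega^0$ in $L^2_tH^b\cap C_tH^{-1}$.
\item[(iii)] For data in a bounded subset of $E\times L^1_tE$, with a random constant $C$ independent of $\kappa\in[0,1]$,
\[
\|\omega^\kappa-\tilde\omega^\kappa\|_{L^\infty_tL^2\cap L^2_tH^b}\le C\big(\|\omega_0-\tilde\omega_0\|_{L^2}+\|f-\tilde f\|_{L^1_tL^2}\big).
\]
\item[(iv)] If $H>1/2$, then $\omega^0$ solves \eqref{eq:main} with $\kappa=0$ in the weak sense \eqref{eq:weak}, where the noise term is an absolutely convergent series of Young integrals.
\end{enumerate}
\end{theorem}

Both theorems are proved in Sec.~\ref{sec:final}. Since the null set does not depend on the data, the initial vorticity and the force may be chosen with full knowledge of the noise. Thm.~\ref{thm:main} is thus a path-by-path result in the spirit of Davie \cite{Da}. We know of no earlier statement of this kind for unbounded vorticity, even when $H=1/2$.

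\begin{remark}[Earlier Linear Results]
For $H=1/2$, a gain of $\beta=1-\gamma$ derivatives is known in mean square, for each fixed datum \cite{GGM,DGP,Ro}. The preprint \cite{OU} proves mean square smoothing and pathwise uniqueness for linear transport by Ornstein--Uhlenbeck fields. Hess-Childs and Rowan \cite{HR} constructed a deterministic field that regularises all data. What we need for the nonlinear problem is a gain of more than half a derivative which also holds for anticipating sources.
\end{remark}

\begin{remark}[The Exponent $\beta$]
Heuristically, large scales sweep a particle across an eddy of size $\ell$ in time $\tau=\ell^{1/H}$. The eddy diffusivity is then $\ell^{2\gamma}\tau^{2H-1}=\ell^{2-2\beta}$. See \cite{CHR} for related thresholds for random ODEs. We do not prove that the exponents in our theorems are optimal.
\end{remark}

\begin{remark}[Notion of Solution]
The limit dynamics is dissipative: \eqref{eq:smooth} and the weak convergence $e^{ik\cdot x}\rightharpoonup0$ give $\int_0^1\|U^0_{0,t}e^{ik\cdot x}\|_{L^2}^2\dd t\to0$ as $|k|\to\infty$. Since the law of $W$ is reversible, a path-by-path theory has to exclude time reversals of dissipative solutions. The mild formulation is the selection made by viscosity. We do not claim uniqueness among all weak solutions. In particular, for $H=1/2$ our theorem complements those of \cite{CM,BG,GLP}, which treat adapted weak solutions and other ranges of exponents.
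\end{remark}

\subsection{Overview of the Proof}
To deal with memory, we split off from each fBm a hierarchy of independent Gaussian steps. Conditionally on everything but the steps of duration at most $h$, the propagator is a product of \emph{independent} contractions. Their mean dynamics is unknown and much stronger than their fluctuations. We therefore use a quantity that unitary motions cannot change, namely a Schatten norm. This gives Prop.~\ref{prop:abs}: if the fluctuations couple frequency $N$ to a higher frequency $M$, then every trajectory spends, up to a small loss and an initial term, no more time at $N$ than at or above $M$. Summing over $N$ gives the smoothing estimate.

To identify the fluctuations when $H>1/2$, we must show that the smallest scales do not create a large drift. For $\gamma\le\frac{1-H}H$ Young's theory cannot do this. Prop.~\ref{prop:lag} uses incompressibility and an induction on time scales instead. The limit $\kappa\to0$ comes from an energy estimate for the two-point function. Given Thm.~\ref{thm:lin}, the nonlinear argument is deterministic.

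\subsection{Notation}
\begin{itemize}
\item $\|\cdot\|$ is the $L^2$ norm for normalised Lebesgue measure, or the operator norm. $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and $\re A=(A+A^*)/2$.
\item For $N=2,4,\dots$, $P_N$ projects on $N/2<|k|\le N$, and $P_1$ projects on $|k|\le1$. $P_{\le L}$ projects on $|k|\le L$. We set $W^{\le K}=P_{\le K}W$ and $W^{>K}=W-W^{\le K}$. The multiplier $\Lambda_L$ has symbol $\min\{1,|k|/L\}$, and $\cP_v$ is convolution with the Gaussian of covariance $v\,\mathrm{Id}$.
\item For $I=[s,t]$ we write $w_I=w_{s,t}=w_t-w_s$ and $U_I=U_{s,t}$. We use the rescaled seminorm
\[
[w]_{a,I}=\sup_{s\le u<v\le t}|w_{u,v}|\,\big(|I|/(v-u)\big)^a,
\]
with the supremum norm in space for vector fields.
\item $\ell(h)=h^H+\sqrt{\kappa h}$. Note that $\ell(h)\le2\sqrt h$ and $\ell(nh)\le n\ell(h)$.
\item At a time scale $h$, $Y\prec a$ means $\|Y\|_{L^q(\PP)}\le C_{q,\eps}h^{-\eps}a$ for all $q<\infty$ and $\eps>0$. An event is \emph{negligible} if its probability is $O(h^Q)$ for every $Q$. Constants do not depend on $\kappa$ unless we say so.
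\end{itemize}

\section{Preliminaries}\label{sec:prelim}
In Sec.~\ref{sec:prelim} and Sec.~\ref{sec:young} we assume $H>1/2$ and fix $\alpha\in(1/2,H)$ and $\vartheta\in(1-\alpha,1/2)$.

\subsection{Young Integration}
The sewing lemma gives the following standard bounds on $I=[s,t]$, see \cite{Ga}. In the second, $X_s=X'_s$.
\begin{gather}
\Big[\int_s^\cdot w(\mathrm dr,X_r)-w_{s,\cdot}(X_s)\Big]_{\alpha}\lesssim[\nabla w]_\alpha[X]_\vartheta,\label{eq:Y1}\\
\Big[\int_s^\cdot w(\mathrm dr,X_r)-\int_s^\cdot w(\mathrm dr,X'_r)\Big]_{\alpha}\lesssim\Big([\nabla w]_\alpha+[\nabla^2w]_\alpha\big([X]_\vartheta+[X']_\vartheta\big)\Big)[X-X']_\vartheta.\label{eq:Y2}
\end{gather}
We also need the Besov form of Young's inequality.

\begin{lemma}\label{lem:young}
Let $w$ be an $a$-H\"older path in a Banach space, with H\"older constant $\|w\|_a$, where $a+\vartheta>1$. Let $F$ take values in the dual space, and let $0<\tau\le t-s$. Suppose that
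\[
\int_s^t|F_r|\dd r\le K,\qquad\int_s^{t-\rho}|F_{r+\rho}-F_r|\dd r\le K(\rho/\tau)^\vartheta\quad\text{for }\rho\le\tau .
\]
Then $|\int_s^tF\dd w|\lesssim\|w\|_a\tau^{a-1}K$.
\end{lemma}
\begin{proof}
Let $F^j$ be the averages of $F$ over nested uniform partitions of mesh $\asymp2^{-j}\tau$. The integral is the limit of $\int F^j\dd w$. The term $j=0$ obeys the bound, and $|\int(F^{j+1}-F^j)\dd w|\lesssim\|w\|_a(2^{-j}\tau)^{a-1}2^{-j\vartheta}K$.
\end{proof}

\subsection{The Fractional Kraichnan Field}
Gaussian tail bounds on each dyadic shell give, for $|I|=h$ and $1\le K\le h^{-C}$,
\begin{equation}\label{eq:gauss}
\begin{gathered}
{[W]_{\alpha,I}}\prec h^H,\qquad[W^{>K}]_{\alpha,I}+K[\nabla\Delta^{-1}W^{>K}]_{\alpha,I}\prec h^HK^{-\gamma},\\
[\nabla^mW^{\le K}]_{\alpha,I}\prec h^HK^{m-\gamma}\quad(m=1,2).
\end{gathered}
\end{equation}
These bounds persist when modes are removed from $W$. By symmetry, $\sum\sigma_\iota(x)\otimes\sigma_\iota(x)$ over any spherical shell of wave vectors is a constant multiple of the identity. We also have, for $p,q\in\mathbb R^d$ and with $|x-y|$ the distance on the torus,
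\begin{equation}\label{eq:two}
\sum_{\iota:\,|k|\le3}|\sigma_\iota(x)\cdot p+\sigma_\iota(y)\cdot q|^2\gtrsim|x-y|^2|p|^2 .
\end{equation}
Indeed, the sum is comparable to $\sum_k|\pi_k(e^{ik\cdot(x-y)}p+q)|^2$, where $\pi_k$ projects on $k^\perp$. Comparing $k$ with $2k$ shows that it controls $|1-e^{ik\cdot(x-y)}|^2|\pi_kp|^2$ for $|k|\le\sqrt2$. The first factor is $\gtrsim|x-y|^2$ for some unit vector $k=\mathsf e_j$. For $l\ne j$ the same is then true for one of $\mathsf e_l$ and $\mathsf e_j+\mathsf e_l$. Two non-parallel $k$ control $|p|$.

Fix a smooth non-decreasing $\Psi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a dyadic interval $I\subset[0,\infty)$ with $|I|\le1$, put $\Psi_I(t)=\Psi((t-\min I)/|I|)$.

\begin{lemma}\label{lem:dec}
There is $c_H>0$ such that fBm has the law of $\bar B+c_H\sum_I|I|^Hg_I\Psi_I$, where the $g_I$ are independent standard Gaussians and $\bar B$ is an independent Gaussian process.
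\end{lemma}
\begin{proof}
For a test function $\varphi$, the variance of $\int\varphi\dd B$ is a multiple of $\int|\hat\varphi|^2|\lambda|^{1-2H}\dd\lambda$. The numbers $\int\varphi\dd\Psi_I$ with $|I|=\tau$ are samples, at spacing $\tau$, of a mollification $\varphi_\tau$ of $\varphi$. Hence
\[
\tau\sum_{|I|=\tau}\Big(\int\varphi\dd\Psi_I\Big)^2\lesssim\int(\varphi_\tau^2+\tau^2\dot\varphi_\tau^2)\dd t\lesssim\int|\hat\varphi|^2(1+\tau|\lambda|)^{-2}\dd\lambda .
\]
Since $0<2H-1<2$, we have $\sum_\tau\tau^{2H-1}(1+\tau|\lambda|)^{-2}\lesssim|\lambda|^{1-2H}$. So for small $c_H$ the covariance of fBm dominates that of the series.
\end{proof}

We realise every $B^\iota$ in this way and set $\cG_h=\sigma(\bar B^\iota,\,g^\iota_I:|I|>h)$. Given $\cG_h$, the increments of $W$ inside different dyadic intervals of length $h$ are independent.

\subsection{The Viscous Propagator}\label{sec:visc}
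Suppose first that $W$ is a smooth divergence-free field. Then $U_{r,t}U_{s,r}=U_{s,t}$, and $U_{s,t}$ is a contraction on $L^2$ and $L^\infty$. A solution with source $F$ satisfies
\begin{equation}\label{eq:energy}
\|\theta_t\|^2+2\kappa\int_s^t\|\nabla\theta_r\|^2\dd r\le\|\theta_s\|^2+2\re\int_s^t\ip{\theta_r}{F_r}\dd r .
\end{equation}
The adjoint is the propagator of the reversed field $W_{t-\cdot}-W_t$. For the Kraichnan field this has the law of $W$, so our estimates apply to adjoints too. Differentiating the pairing of a forward and a backward solution gives
\begin{equation}\label{eq:duh}
\ip{(U^\kappa_{s,t}-U^{\kappa'}_{s,t})f}g=(\kappa'-\kappa)\int_s^t\ip{\nabla U^\kappa_{s,r}f}{\nabla U^{\kappa'*}_{r,t}g}\dd r,
\qquad\|U^\kappa_{s,t}-U^{\kappa'}_{s,t}\|\le\frac{|\kappa-\kappa'|}{\sqrt{\kappa\kappa'}} .
\end{equation}

\begin{lemma}\label{lem:visc}
For fixed $\kappa>0$, the map $W\mapsto U^\kappa_{s,t}$ is Lipschitz in operator norm on bounded subsets of $C^\alpha_tL^\infty_x$, uniformly in $s,t$. On such sets, $\|(U^\kappa_{s,t}-1)f\|\le C_\kappa\sqrt{t-s}\,\|\nabla f\|$.
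\end{lemma}
\begin{proof}
Let $A<\infty$ be the best constant in the last inequality for $U$ and $U^*$. Let $\phi_r=U^*_{r,t}g$ with $\|g\|=1$. By \eqref{eq:energy}, $\|\phi_{\cdot+\rho}-\phi\|_{L^2_tL^2}\le A\sqrt{\rho/\kappa}$. We have
\[
\ip{(U_{s,t}-1)f}g=-\int_s^t\ip{\mathrm dW\cdot\nabla f}{\phi_r}-\kappa\int_s^t\ip{\nabla f}{\nabla\phi_r}\dd r .
\]
Lem.~\ref{lem:young} with $\tau=(t-s)/(1+A^2/\kappa)$ gives $A\lesssim1+\|W\|_\alpha(1+A^2/\kappa)^{1-\alpha}$. This bounds $A$, because $2(1-\alpha)<1$.

For two fields, $\ip{(U_{s,t}-U'_{s,t})f}g=\int\ip{\mathrm d(W'-W)\cdot\nabla\theta_r}{\phi_r}$ with $\theta_r=U'_{s,r}f$. The form $\ip{\xi\cdot\nabla\theta}\phi$ is antisymmetric for divergence-free $\xi$. So in a time increment we may put the gradient on the factor that is not incremented. Lem.~\ref{lem:young} then gives the Lipschitz bound.
\end{proof}

This defines $U^\kappa$ for the Kraichnan field, for all $\kappa>0$ at once, and the properties above pass to the limit.

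\subsection{Products of Independent Contractions}
\begin{proposition}\label{prop:abs}
Let $U_0,\dots,U_{n-1}$ be independent random contractions on a separable Hilbert space. Let $0\le A,D\le1$ be deterministic, with $A$ of finite rank $r\ge1$. Put $T=1-D$ and $\tilde U_j=TU_jT$. Suppose there are random operators $Y_j$ with
\begin{equation}\label{eq:hyp}
\begin{aligned}
\E Y_j^*Y_j&=A,&\qquad\re\E Y_j^*\tilde U_j&\ge\tfrac12A-C_0D,\\
\E Y_jY_j^*&\le C_0D,&\re\E\tilde U_jY_j^*&\le C_0D .
\end{aligned}
\end{equation}
Then there is a random variable $\mathcal Z$, with $\|\mathcal Z\|_{L^q}\lesssim_{C_0,q,\eps}(nr)^\eps$ for all $q,\eps$, such that almost surely
\[
\sum_{j=i}^{n-1}\ip{A\theta_j}{\theta_j}\le\mathcal Z\Big(\|\theta_i\|^2+\sum_{j=i}^n\ip{D\theta_j}{\theta_j}\Big)
\]
for every $i$ and every sequence with $\theta_{j+1}=U_j\theta_j$ for $j\ge i$.
\end{proposition}
\begin{proof}
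See App.~\ref{app}.
\end{proof}

\section{Young Case: $H\in(1/2,1)$}\label{sec:young}
In the proofs of this section we truncate $W$ to a large ball of wave vectors, containing all the modes that we single out. No constant depends on the truncation. The conclusions about $U^\kappa$ pass to the full field by Lem.~\ref{lem:visc} and Fatou's lemma.

\subsection{Particle Estimates Below the Young Threshold}
Let $\tilde B$ be an independent Brownian motion and let
\[
\mathrm dX_t=W(\mathrm dt,X_t)+\sqrt{2\kappa}\dd\tilde B_t .
\]
Then $U_{s,t}^*f(x)$ is the $\tilde B$-expectation of $f(X_t)$ when $X_s=x$. We take $X_0$ uniform and independent of the noise. The flow preserves volume, so each $X_t$ is uniform on the torus and independent of $(W,\tilde B)$. In particular, the laws below do not depend on the position of the interval $I$. Define
\[
Z^\tau_t=\int_0^tW^{>1/\ell(\tau)}(\mathrm dr,X_r).
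\]

\begin{proposition}\label{prop:lag}
Let $\tau$ and $h=n\tau$ be dyadic, with $1\le n\le h^{-\gamma/20}$. For $|I|=h$,
\[
[X]_{\vartheta,I}\prec\ell(h),\qquad[Z^\tau]_{\alpha,I}\prec n^\alpha\tau^H\ell(\tau)^\gamma .
\]
\end{proposition}

\begin{proof}
Fix $0<\eps<\min\{\gamma/10,(H-\alpha)/2\}$, then $\eps'>0$ much smaller, and then $Q$ large. Time scales are small in terms of these choices. Constants $C$ in exponents depend only on $d$. Put $z(\tau)=\tau^{H-\eps}\ell(\tau)^\gamma$. We prove by induction on the dyadic scale that
\begin{equation}\label{eq:ind}
\PP\big([Z^\rho]_{\alpha,I}>z(\rho)\big)\le\rho^Q,\qquad|I|=\rho .
\end{equation}
For tiny $\rho$ this is trivial, since $Z^\rho=0$ by the truncation. Assume it for all dyadic $\rho\le\tau$, and write $z=z(\tau)$, $\ell=\ell(\tau)$.

\textbf{Step 1.} Call an interval $I=[s,s+\tau]$ \emph{good} if $[Z^\tau]_{\alpha,I}\le z$, if $\sqrt\kappa[\tilde B]_{\vartheta,I}\le\tau^{-\eps'}\ell$, and if \eqref{eq:gauss} holds for $K=1/\ell$ with the factor $\tau^{-\eps'}$. This fails with probability at most $2\tau^Q$. On a good interval, \eqref{eq:Y1} gives $[X]_\vartheta\lesssim\tau^{-\eps'}\ell+\tau^{H-\eps'}\ell^{\gamma-1}[X]_\vartheta$, and the last coefficient is small. Hence
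\begin{equation}\label{eq:euler}
[X]_{\vartheta,I}\lesssim\tau^{-\eps'}\ell,\qquad|X_I-W_I(X_s)-\sqrt{2\kappa}\tilde B_I|\lesssim z\lesssim\tau^{\gamma/4}\ell .
\end{equation}
On a union of at most $n$ adjacent good intervals, the error of the Euler step is $\lesssim n^2z$. The same definitions and bounds apply at each dyadic $\rho\le\tau$.

We also record a crude tail bound. On an interval of length $\rho\le\tau$ we have $[X]_\vartheta+[Z^\tau]_\alpha\lesssim1$ outside probability $O(\rho^Q)$, by \eqref{eq:euler} and by \eqref{eq:Y1} applied to $Z^\tau-Z^\rho$. So for $\tau\le|I|\le1$,
\begin{equation}\label{eq:crude}
\PP\big([X]_{\vartheta,I}+[Z^\tau]_{\alpha,I}>\rho^{-2}\big)\lesssim\rho^{Q-1}\qquad\text{for all dyadic }\rho\le\tau .
\end{equation}

\textbf{Step 2.} Let $t_i=i\tau$ and $I_i=[t_i,t_{i+1}]$. Let $\cF_i$ be generated by $\cG_\tau$, $X_0$ and the noise up to $t_i$. For $n\le i<2n$, put $\zeta_i=Z^\tau_{I_i}\mathbf 1_{\{I_i\text{ good}\}}$. By conditional independence, $\E[\zeta_i|\cF_i]=m_i(X_{t_i})$ for a $\cG_\tau$-measurable function $m_i$ with $|m_i|\le z$. We claim that for $1\le k\le n$ and a given $v\asymp k\ell^2$,
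\begin{equation}\label{eq:osc}
\|\cP_vm_i\|_\infty\le\tau^{-C\eps'}zk^{-1/2}\quad\text{outside probability }\tau^{Q-C}.
\end{equation}
Let $\phi$ be a translate of the periodic kernel of $\cP_v$. Given the noise, each $X_r$ is uniform. So the average of $\int_{I_i}\phi(X_r)\dd Z^\tau_r$ over $X_0$ is $\int\phi W^{>1/\ell}_{I_i}\dd x$. Therefore
\begin{align*}
\int\phi\,m_i\dd x={}&\E\Big[\mathbf 1_{\rm good}\int_{I_i}\big(\phi(X_{t_i})-\phi(X_r)\big)\dd Z^\tau_r\,\Big|\,\cG_\tau\Big]+\E\Big[\int\phi W^{>1/\ell}_{I_i}\dd x\,\Big|\,\cG_\tau\Big]\\
&-\E\Big[\mathbf 1_{\rm bad}\int_{I_i}\phi(X_r)\dd Z^\tau_r\,\Big|\,\cG_\tau\Big].
\end{align*}
Let $R\asymp\tau^{-\eps'}\ell$. By Young's inequality and \eqref{eq:euler}, the first term is
\[
\lesssim zR\int\sup_{|y|\le R}|\nabla\phi(x+y)|\dd x\lesssim zRv^{-1/2}(1+Rv^{-1/2})^d .
\]
After an integration by parts, the second is $\lesssim v^{-1/2}\E[\|\nabla\Delta^{-1}W^{>1/\ell}_{I_i}\|_\infty|\cG_\tau]\prec k^{-1/2}\tau^H\ell^\gamma$. The third is at most $\tau^{-C}\E[\mathbf 1_{\rm bad}(1+[X]_\vartheta)[Z^\tau]_\alpha|\cG_\tau]$, which has mean at most $\tau^{Q-C}$ by \eqref{eq:crude}. These bounds do not depend on the translate. Since $zk^{-1/2}\ge\tau^3$, Markov's inequality gives \eqref{eq:osc}.

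\textbf{Step 3.} We deduce that for $1\le k\le n$,
\begin{equation}\label{eq:mix}
|\E[\zeta_i|\cF_{i-k}]|\le\tau^{-C\eps'}zk^{-1/2}\quad\text{outside probability }\tau^{Q-C}.
\end{equation}
We use one-step Euler approximations, as Fournier and Printems do \cite{FP}. With $v_\rho=\ell(\rho)^2\rho^{\gamma/4}$, we have almost everywhere
\[
m_i=\cP_{v_\tau}m_i+\sum_{\rho<\tau\text{ dyadic}}(\cP_{v_\rho}-\cP_{v_{2\rho}})m_i .
\]
The term with index $\rho$ has Lipschitz constant $\lesssim zv_\rho^{-1/2}$. In it, replace $X_{t_i}$ by its Euler approximation over $J=[t_i-\rho,t_i]$. If $J$ is good, this costs $O(z\rho^{\gamma/8})$. Condition on everything except the $g^\iota_J$ and the increments of $\tilde B$ on $J$. The approximation is then Gaussian with covariance $\asymp\ell(\rho)^2\mathrm{Id}$, while $m_i$ is fixed. So the conditional mean of the approximated term is $O(zv_{2\rho}/\ell(\rho)^2)=O(z\rho^{\gamma/4})$.

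In $\cP_{v_\tau}m_i$, use the Euler approximation over $[t_{i-k},t_i]$. If its $k$ subintervals are good, the cost is $O(zn^2\tau^{\gamma/8})=O(zn^{-1/2})$. Averaging over the $g^\iota_{I_l}$ and the increments of $\tilde B$ on $I_l$, $i-k\le l<i$, produces a value of $\cP_vm_i$ with $v\asymp k\ell^2$. All the bad events contribute a random variable of mean $O(\tau^{Q-1})$. Now \eqref{eq:mix} follows from \eqref{eq:osc} and Markov's inequality.

\textbf{Step 4.} We sum with a dyadic martingale decomposition, as in \cite{PUW}. Write $\E_j=\E[\,\cdot\,|\cF_j]$. For a block of $n'\le n$ consecutive indices, choose a power of two $k_*\in(n'/2,n']$ and write
\[
\zeta_i=(\zeta_i-\E_{i-1}\zeta_i)+\sum_{k=1,2,4,\dots,k_*/2}(\E_{i-k}-\E_{i-2k})\zeta_i+\E_{i-k_*}\zeta_i .
\]
The sum over $i$ of the terms of level $k$ splits into $k$ martingales with $O(n'/k)$ differences each. Truncate these differences at twice the bound \eqref{eq:mix} and recentre them. This changes the sum by at most $\tau^{Q-C}$ in $L^1$. By Azuma's inequality the level contributes at most $\tau^{-C\eps'}z\sqrt{n'}$. The first term gives two martingales with differences at most $2z$, and the last is bounded directly by \eqref{eq:mix}. Hence, outside probability $\tau^{Q-C}$, all the $I_i$ are good and every block sum is at most $\tau^{-C\eps'}z\sqrt{n'}$. As $\alpha>1/2$, we get on $I=[h,2h]$
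\begin{equation}\label{eq:step}
[Z^\tau]_{\alpha,I}\le\tau^{-C\eps'}n^\alpha z(\tau)\quad\text{outside probability }\tau^{Q-C}.
\end{equation}

\textbf{Step 5.} To prove \eqref{eq:ind} at scale $h$, take $n\asymp h^{-\eps/2}$. The bound \eqref{eq:step} is at most $\tau^{-C\eps'}n^{\alpha-H+\eps}z(h)\le z(h)/2$. The difference $Z^h-Z^\tau$ involves only frequencies between $1/\ell(h)$ and $1/\ell(\tau)$. By \eqref{eq:Y1}, \eqref{eq:gauss} and $[X]_{\vartheta,I}\lesssim n\tau^{-\eps'}\ell(\tau)$,
\[
[Z^h-Z^\tau]_{\alpha,I}\lesssim n\tau^{-2\eps'}h^H\ell(h)^\gamma,
\]
which is also at most $z(h)/2$. The exceptional probability is $\tau^{Q-C}\le h^Q$ for large $Q$, because $\tau\asymp h^{1+\eps/2}$. This closes the induction.

So \eqref{eq:euler} and \eqref{eq:step} hold at all small scales, with $\eps$ arbitrarily small and $Q$ arbitrarily large. Together with \eqref{eq:crude}, they give the stated moment bounds.
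\end{proof}

\subsection{Response to a Single Step}
Let $I=[s,t]$ be a dyadic interval of length $h$, and let $3\le M\le L\le1/\ell(h)$. Put
\[
\xi=c_Hh^H\sum_{\iota:\,M/4<|k|\le M}g^\iota_I\sigma_\iota,\qquad V=\xi\cdot\nabla .
\]
Then $\E[\xi(x)\otimes\xi(x)]=\delta^2\mathrm{Id}$ with $\delta\asymp h^HM^{-\gamma}$. Let $W'=W-2\xi\Psi_I$ be the field obtained by changing the signs of these $g^\iota_I$, and let $U'$ be its propagator. This reflection preserves the law of the noise given $\cG_h$.

\begin{lemma}\label{lem:resp}
There are $c_0>0$ and $\eta\prec L\ell(h)+h^{c_0}$ such that $\cR=\frac12(U_I-U'_I)+V$ satisfies
\begin{equation}\label{eq:resp0}
\|\cR f\|+\|\cR^*f\|\le\eta\delta\|\nabla f\|\qquad\text{whenever }f=P_{\le2L}f .
\end{equation}
Consequently,
\begin{equation}\label{eq:resp}
\|P_{\le2L}\cR\theta\|+\|P_{\le2L}\cR^*\theta\|\lesssim\eta\delta L\|\Lambda_L\theta\|\qquad\text{for all }\theta\in L^2 .
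\end{equation}
The same holds on $\T^{2d}$ for $U^\kappa\otimes U^\nu$ and $V\otimes1+1\otimes V$, if $\nu\in[\kappa/2,\kappa]$. Moreover, for each $\eps>0$, all $s\le t\le1$ and all $f\in H^1$,
\begin{equation}\label{eq:e}
\|(U_{s,t}-1)f\|+\|(U^*_{s,t}-1)f\|\le\Xi_{\kappa,\eps}(t-s)^{-\eps}\ell(t-s)\|\nabla f\|,
\end{equation}
where every moment of $\Xi_{\kappa,\eps}$ is bounded uniformly in $\kappa$.
\end{lemma}

\begin{proof}
Let $X,X'$ be driven by $W,W'$ and the same $\tilde B$, from the same uniform point $x$ at time $s$. Prop.~\ref{prop:lag} applies to both. Take $n\asymp h^{-\gamma/20}$, $\tau=h/n$ and $K=1/\ell(\tau)$. Then
\[
X-X'=2\int\xi(X')\dd\Psi_I+\int\big(W^{\le K}(\mathrm dr,X)-W^{\le K}(\mathrm dr,X')\big)+Z^\tau_{s,\cdot}-Z'^\tau_{s,\cdot}.
\]
The last two terms have seminorm $\prec n^{\alpha-H}\delta$. The coefficient in \eqref{eq:Y2} for the middle term is $\prec n^2\ell(\tau)^\gamma\lesssim h^{\gamma/4}$, so this term can be absorbed outside a negligible event. On that event we use $[X-X']_\vartheta\le[X]_\vartheta+[X']_\vartheta$. Since $\|\xi\|_\infty+M^{-1}\|\nabla\xi\|_\infty\prec\delta$, we obtain
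\begin{equation}\label{eq:disp}
|X_t-X'_t-2\xi(x)|\prec\delta\big(M\ell(h)+h^{c_0}\big),\qquad\varrho:=|X_I|+|X'_I|\prec\ell(h).
\end{equation}

If $f=P_{\le2L}f$, then
\[
|\nabla f(x+y)|+L^{-1}|\nabla^2f(x+y)|\lesssim(1+L|y|)^{d+1}f^\sharp(x),\qquad f^\sharp=|\nabla f|*L^d(1+L|\cdot|)^{-d-1}.
\]
Taylor's formula gives $|\cR^*f|\lesssim\chi f^\sharp$, where $\chi(x)$ is the $\tilde B$-expectation of
\[
\big(|X_t-X'_t-2\xi(x)|+L\varrho|\xi(x)|\big)(1+L\varrho)^{d+1}.
\]
By H\"older's inequality and the convolution inequality, $\|\chi f^\sharp\|\lesssim L^{d/q}\|\chi\|_{L^q_x}\|\nabla f\|$ for every $q\ge2$. As $x$ is uniform, \eqref{eq:disp} bounds $\|\chi\|_{L^q_x}$. Taking $q$ large proves \eqref{eq:resp0} for $\cR^*$. Time reversal gives it for $\cR$.

For \eqref{eq:resp}, split $\theta$ at frequency $2L$ and use $\|P_{\le2L}\cR\|=\|\cR^*P_{\le2L}\|$ on the high part. On $\T^{2d}$ the same proof applies to two particles with independent starting points and independent $\tilde B$.

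The same argument with $L=1/\ell(h)$ gives $\sup_f\|(U_I^*-1)f\|/\|\nabla f\|\prec\ell(h)$, frequencies above $L$ being trivial. This quantity is subadditive in $I$, so dyadic chaining gives \eqref{eq:e}.
\end{proof}

\subsection{Smoothing at Fixed Viscosity}
\begin{proposition}\label{prop:kato}
For $0<b<\beta$, every moment of
\[
\sup_{s\le1}\ \sup_{\|\theta\|\le1}\int_s^1\|U^\kappa_{s,t}\theta\|_{H^b}^2\dd t
\]
is bounded uniformly in $\kappa\in(0,1]$.
\end{proposition}

\begin{proof}
Fix a small $\eps>0$. For large dyadic $N$, put $M=N^{1+\eps}$ and choose a dyadic $h$ with $h^H\asymp N^{-1-3\eps}$. Then
\[
Mh^H\asymp N^{-2\eps},\qquad h\delta^{-2}N^{-2}\asymp h^{1-2H}M^{2\gamma}N^{-2}\lesssim N^{-2\beta+5\eps}.
\]
We claim that outside a negligible event, every solution $\theta_t=U_{s,t}\theta_s$ satisfies
\begin{equation}\label{eq:shell}
\int_s^1\|P_N\theta_t\|^2\dd t\le N^{b\eps}\Big(N^{-2\beta+5\eps}\|\theta_s\|^2+\int_s^1\|\Lambda_M\theta_t\|^2\dd t\Big).
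\end{equation}
If $\kappa>h^{2H-1}$, this follows from \eqref{eq:energy}. So assume $\kappa\le h^{2H-1}$, which gives $\ell(h)\le2h^H$.

\textbf{Step 1.} We apply Prop.~\ref{prop:abs} conditionally on $\cG_h$, and in this step $\E$ is the conditional expectation. Take $U_j=U_{jh,(j+1)h}$. Let $V_j$ and $U'_j$ be as in Lem.~\ref{lem:resp} with $L=M$, and set
\[
Y_j=-V_jP_N,\qquad A=-\delta^2\Delta P_N,\qquad D=\delta^2N^2\Lambda_M^2 .
\]
We drop the index $j$. Since $\E V^*V=-\delta^2\Delta$, we have $\E Y^*Y=-\E Y^*V=A$. The function $Y^*\theta=P_N\dv(\xi\theta)$ depends only on the frequencies $M/8\le|k|\le2M$ of $\theta$. Hence $\E YY^*=-\E VY^*\lesssim D$.

Define $\tilde\cR=\frac12T(U-U')T+V=T\cR T+(V-TVT)$. Since $\|1-T\|\le\delta^2N^2$, it satisfies \eqref{eq:resp0} and \eqref{eq:resp} with some $\eta\prec N^{-2\eps}$. Outside a negligible event in $\cG_h$, we have $\E\eta^2\le(N/M)^2$ for all $j$, and so
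\[
\E\|P_{\le2M}\tilde\cR\theta\|^2+\E\|P_{\le2M}\tilde\cR^*\theta\|^2\lesssim\ip{D\theta}\theta .
\]
The reflection changes the sign of $Y$. Therefore
\[
\E Y^*\tilde U=A+\E Y^*\tilde\cR,\qquad\E\tilde UY^*=\E YY^*+\E\tilde\cR Y^* .
\]
As $Y=P_{\le2M}YP_{\le2M}$, the Cauchy--Schwarz inequality gives \eqref{eq:hyp} with $C_0\lesssim1$.

\textbf{Step 2.} Outside a negligible event, \eqref{eq:e} gives $\|(U_{r,t}-1)f\|\le M^{-1}\|\nabla f\|$ whenever $t-r\le h$. For such times, $\|\theta_t-\theta_r\|\lesssim\|\Lambda_M\theta_r\|$. So for $jh\le t\le(j+1)h$,
\[
\|P_N\theta_t\|\lesssim\|P_N\theta_{jh}\|+\|\Lambda_M\theta_{jh}\|,\qquad\|\Lambda_M\theta_{(j+1)h}\|\lesssim\|\Lambda_M\theta_t\| .
\]
Multiply the conclusion of Prop.~\ref{prop:abs} by $h\delta^{-2}N^{-2}$ and replace sums by integrals. The first, incomplete step contributes $O(h)\|\theta_s\|^2$. Since $\mathcal Z\prec1$, this proves \eqref{eq:shell}.

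\textbf{Step 3.} There is therefore a random $N_*$, with all moments bounded uniformly in $\kappa$, such that \eqref{eq:shell} holds for all $N\ge N_*$. We have $\|\Lambda_M\theta\|\le M^{-b}\|\theta\|_{H^b}$. If $7\eps\le2(\beta-b)$, it follows that
\[
N^{2b}\int_s^1\|P_N\theta_t\|^2\dd t\le N^{-b\eps}\Big(\|\theta_s\|^2+\int_s^1\|\theta_t\|_{H^b}^2\dd t\Big),\qquad N\ge N_* .
\]
The last integral is finite by \eqref{eq:energy}. We may take $N_*$ larger than any fixed constant. Summing over $N\ge N_*$ and absorbing gives $\int_s^1\|\theta_t\|^2_{H^b}\dd t\lesssim N_*^{2b}\|\theta_s\|^2$.
\end{proof}

\subsection{Comparison of Viscosities}
\begin{proposition}\label{prop:cauchy}
There is $c>0$ such that for $\kappa/2\le\kappa'\le\kappa\le1$ and $s\le t\le1$,
\[
\E|\ip{(U^\kappa_{s,t}-U^{\kappa'}_{s,t})f}g|^2\lesssim\kappa^c\|f\|_{C^1}^2\|g\|^2 .
\]
\end{proposition}

\begin{proof}
We may assume that $\kappa$ is small, $s=0$, and $f,g$ are real with $\|f\|_{C^1}=\|g\|=1$. Put $\theta^\nu_r=U^\nu_{0,r}f$ and $\phi^\nu_r=U^{\nu*}_{r,t}g$. The pairing $\ip{\theta^\nu_r}{\phi^\nu_r}$ equals $\ip{U^\nu_{0,t}f}g$ for every $r$. Applying \eqref{eq:duh} to one factor of the square, we see that it suffices to bound
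\begin{equation}\label{eq:target}
\kappa\,\Big|\int_0^t\E\big[\ip{\nabla\theta^\kappa_r}{\nabla\phi^{\kappa'}_r}\ip{\theta^\nu_r}{\phi^\nu_r}\big]\dd r\Big|,\qquad\nu\in\{\kappa,\kappa'\}.
\end{equation}
For small $\eps>0$, choose a dyadic $h$ with $h^{2H-1+\eps}\asymp\kappa$, and put $L=h^{\eps-H}$. Then $\ell(h)\asymp h^H$.

\textbf{Step 1.} We first remove frequencies above $L$. Let $m=(1-L^{-2}\Delta)^{-1}$, $\Gamma=(1-m)^{1/2}$ and $\theta=\theta^\nu$. The chain rule gives
\[
\|\Gamma\theta_r\|^2+2\nu\int_0^r\|\nabla\Gamma\theta\|^2=\|\Gamma f\|^2+\int_0^r\mathcal Q(\mathrm dW;\theta,\theta),
\]
where $\mathcal Q(\xi;\theta,\phi)=\ip{\xi\cdot\nabla\theta}{m\phi}+\ip{\xi\cdot\nabla\phi}{m\theta}$. By antisymmetry,
\[
\mathcal Q(\xi;\theta,\phi)=-\ip{(1-m)\theta}{\xi\cdot\nabla m\phi}-\ip{(1-m)\phi}{\xi\cdot\nabla m\theta}.
\]
We can estimate this directly, or integrate by parts using $1-m=-L^{-2}\Delta m$. Since $\|\nabla m\phi\|\le L\|\Gamma\phi\|$, we get
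\[
|\mathcal Q(\xi;\theta,\phi)|\lesssim\big(\|\nabla\xi^{\le L}\|_\infty+L\|\xi^{>L}\|_\infty\big)\|\Gamma\theta\|\|\Gamma\phi\| .
\]
By \eqref{eq:energy} and \eqref{eq:e}, $\|\Gamma\theta\|_{L^2_tL^2}\lesssim L^{-1}\kappa^{-1/2}$ and $\|\theta_{\cdot+\rho}-\theta\|_{L^2_tL^2}\lesssim\Xi_{\nu,\eps'}\rho^{-\eps'}\ell(\rho)\kappa^{-1/2}$. Apply Lem.~\ref{lem:young} with $\tau=h$ and $a$ close to $H$. Uniformly in $r\ge h$, the last integral is
\[
\prec L^{1-\gamma}h^{H-1}L^{-2}\kappa^{-1}\lesssim h^{\gamma H-3\eps}.
\]
For $r\le h$ we use \eqref{eq:e} directly. For small $\eps$ this yields
\begin{equation}\label{eq:tail}
\E\sup_{r\le1}\|\Gamma\theta_r\|^2+\kappa\,\E\int_0^1\|\nabla\Gamma\theta_r\|^2\dd r\lesssim h^\eps .
\end{equation}
Let $S$ be a smooth Fourier cutoff, equal to $1$ on $|k|\le L/2$ and to $0$ on $|k|\ge L$. By \eqref{eq:tail}, we may replace $\theta^\kappa,\theta^\nu$ in \eqref{eq:target} by $S\theta^\kappa,S\theta^\nu$, with error $O(h^{\eps/2})$.

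\textbf{Step 2.} For $v\in[0,h)$, consider the grid $r_j=v+jh$ in $[0,t]$. Since $W$ has stationary increments, we may use the decomposition of Lem.~\ref{lem:dec} aligned with this grid. Define functions on $\T^{2d}$ by
\[
R_j=\E[\theta^\kappa_{r_j}\otimes\theta^\nu_{r_j}|\cG_h],\qquad\Pi_j=\E[\phi^{\kappa'}_{r_j}\otimes\phi^\nu_{r_j}|\cG_h].
\]
Put $\mathbf S=S\otimes S$ and $\av{a_j}=\kappa\int_0^h\sum_j\E a_j\dd v$. Past and future are independent given $\cG_h$, so the modified \eqref{eq:target} equals $|\av{\ip{\nabla_x\mathbf SR_j}{\nabla_x\Pi_j}}|$. By \eqref{eq:energy}, $\av{\|\nabla R_j\|^2+\|\nabla\Pi_j\|^2}\lesssim1$. It remains to show that $\av{\|\nabla_x\mathbf SR_j\|^2}$ is small.

Let $\mathbf U=U^\kappa\otimes U^\nu$ on the $j$-th step. Then $R_{j+1}=\E[\mathbf U|\cG_h]R_j$. Since $\mathbf U$ is a contraction, the loss of norm dominates the conditional variance of $\mathbf UR_j$, and so
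\[
\|R_j\|^2-\|R_{j+1}\|^2\ge\tfrac14\E\big[\|(\mathbf U-\mathbf U')R_j\|^2\big|\cG_h\big].
\]
Use Lem.~\ref{lem:resp} with $M=3$, and let $\mathbf V=V\otimes1+1\otimes V$. By \eqref{eq:resp}, the commutator bound $\|[\mathbf S,\mathbf V]\|\lesssim\|\nabla\xi\|_\infty$ and \eqref{eq:two},
\[
\big\||x-y|\nabla_x\mathbf SR_j\big\|^2\lesssim h^{-2H}\big(\|R_j\|^2-\|R_{j+1}\|^2\big)+1+\E[\eta^2|\cG_h]\min\{\|\nabla R_j\|^2,L^2\},
\]
with $\eta\prec h^\eps$. Summing gives
\begin{equation}\label{eq:off}
\av{\||x-y|\nabla_x\mathbf SR_j\|^2}\lesssim\kappa h^{1-2H}+\kappa+h^\eps\lesssim h^\eps .
\end{equation}
Near the diagonal we use the maximum principle, which gives $\|S\theta^\nu\|_\infty\lesssim1$. By Jensen's inequality and \eqref{eq:energy},
\begin{equation}\label{eq:near}
\av{\|\mathbf 1_{|x-y|\le\varrho}\nabla_x\mathbf SR_j\|^2}\lesssim\varrho^d .
\end{equation}
Taking $\varrho=h^{\eps/4}$ gives $\av{\|\nabla_x\mathbf SR_j\|^2}\lesssim h^{\eps/2}$, which is a positive power of $\kappa$.
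\end{proof}

\section{Brownian Case: $H=1/2$}\label{sec:bm}
We show that Lem.~\ref{lem:resp}, Prop.~\ref{prop:kato} and Prop.~\ref{prop:cauchy} also hold for $H=1/2$, with \eqref{eq:lin} read in the Stratonovich sense. For truncated noise the coefficients are smooth. The Feynman--Kac formula and rough path continuity then define $U^\kappa$ as a Wong--Zakai limit, for all $\kappa,s,t$ at once \cite{DFS}. The particle equation has no It\^o correction, since $\sigma_\iota\cdot\nabla\sigma_\iota=0$.

\emph{Response and smoothing.} Take $\cG_h$ trivial. Let $\hat W$ be the part of $W$ with $M/4<|k|\le M$ and put $\xi=\hat W_I$. Obtain $W'$ by changing the sign of the increments of $\hat W$ inside $I$. Then
\[
X-X'=2\int\hat W(\mathrm dr,X')+\int\big(W(\mathrm dr,X)-W(\mathrm dr,X')\big).
\]
We have $\sum_\iota|\sigma_\iota(x)-\sigma_\iota(y)|^2\lesssim|x-y|^{2\gamma}$. By the Burkholder--Davis--Gundy inequality, $y=\|\sup_I|X-X'|\|_{L^q}$ satisfies $y\lesssim\delta+h^{1/2}y^\gamma$. Since $h^{1/2}\delta^\gamma\asymp\delta(M\delta)^\gamma\lesssim\delta h^{\gamma^2/2}$, we get $y\lesssim\delta$, and the second integral is $O(\delta h^{\gamma^2/2})$ in $L^q$. The first term differs from $2\xi(x)$ by $O(\delta Mh^{1/2})$. This is \eqref{eq:disp}. The rest of the proof of Lem.~\ref{lem:resp} and the proof of Prop.~\ref{prop:kato} are unchanged.

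\emph{Comparison.} By independence of increments, \eqref{eq:target} equals $\kappa|\int\ip{\nabla_xR_r}{\nabla_x\Pi_r}\dd r|$, where $R_r=\E[\theta_r^\kappa\otimes\theta_r^\nu]$ and $\Pi_r=\E[\phi_r^{\kappa'}\otimes\phi_r^\nu]$. With $\mathbf V_\iota=\sigma_\iota(x)\cdot\nabla_x+\sigma_\iota(y)\cdot\nabla_y$, It\^o's formula gives
\[
\partial_rR=\Big(\tfrac12\sum_\iota\mathbf V_\iota^2+\kappa\Delta_x+\nu\Delta_y\Big)R .
\]
The energy identity and \eqref{eq:two} yield $\kappa\int\||x-y|\nabla_xR\|^2\dd r\lesssim\kappa$, which replaces \eqref{eq:off}. The bound \eqref{eq:near} holds as before, and Prop.~\ref{prop:cauchy} follows.

\emph{Removing the truncation.} Let $\theta^n,\theta^{n'}$ solve \eqref{eq:lin} from $f$ at time $s$, with the noise truncated at $n<n'$. It\^o's formula for $\|\theta^n-\theta^{n'}\|^2$ and \eqref{eq:energy} give $\E\sup_t\|\theta^n_t-\theta_t^{n'}\|^2\le C_\kappa n^{-\gamma}\|f\|^2$. The bounds \eqref{eq:e} and \eqref{eq:duh} give equicontinuity in $s$ and $\kappa$. Along a subsequence the propagators therefore converge almost surely in the strong operator topology, uniformly in $s,t$, for every $\kappa>0$. The limit is a contraction propagator. It inherits \eqref{eq:energy}, the inequality in \eqref{eq:duh}, \eqref{eq:e} and both propositions.

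\section{Path-by-Path Well-Posedness}\label{sec:final}
We now allow any $H\in[1/2,1)$.

\subsection{The Linear Equation}
\begin{proof}[Proof of Thm.~\ref{thm:lin}]
\textbf{Step 1.} Let $e_k=e^{ik\cdot x}$. By \eqref{eq:duh}, $\ip{U^\kappa_{s,t}e_k}{e_l}$ is Lipschitz in $\log\kappa$. By \eqref{eq:e}, it is $1/4$-H\"older in $(s,t)$ for each $\kappa$, with a constant whose moments are $O(1+|k|+|l|)$. For $\kappa\in[\kappa_0/2,\kappa_0]$, apply Prop.~\ref{prop:cauchy} on a net in $(\log\kappa,s,t)$ whose mesh is a small power of $\kappa_0$. Summing over dyadic ranges of $\kappa$, we get for some $c>0$
\begin{equation}\label{eq:rate}
\E\sup_{\kappa\le\kappa_0}\sup_{s\le t}|\ip{(U^\kappa_{s,t}-U^{\kappa_0}_{s,t})e_k}{e_l}|\lesssim(1+|k|+|l|)\,\kappa_0^c .
\end{equation}
Since the operators are contractions, this proves (i).

\textbf{Step 2.} Let $a_N(\kappa)\le1$ be the best constant in the two inequalities
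\[
\int_s^1\|P_NU^\kappa_{s,t}\theta\|^2\dd t\le a_N^2\|\theta\|^2,\qquad\int_0^t\|P_NU^{\kappa*}_{s,t}\theta\|^2\dd s\le a_N^2\|\theta\|^2 .
\]
Let $\mathcal D^\kappa G(t)=\int_0^tU^\kappa_{s,t}G_s\dd s$, acting on $L^2_tL^2$. The triangle $\{s<t\}$ is the union of the squares $I_-\times I_+$, where $I_\pm$ are the halves of a dyadic interval $I$. On such a square $U_{s,t}$ factors through the midpoint of $I$. The squares of a given size $\tau$ therefore form a block diagonal operator, and
\begin{equation}\label{eq:RM}
\|P_N\mathcal D^\kappa P_L\|\le\sum_{\tau\text{ dyadic}}\min\{a_Na_L,\tau\}\lesssim a_Na_L\log\frac2{a_Na_L}.
\end{equation}
Conversely, \eqref{eq:energy} gives $\|\mathcal D^\kappa P_NG(t)\|^2\le2\|P_N\mathcal D^\kappa P_N\|\|G\|^2_{L^2_tL^2}$. By duality and time reversal,
\begin{equation}\label{eq:conv}
a_N(\kappa)^2\le2\|P_N\mathcal D^\kappa P_N\| .
\end{equation}

Fix $b<b'<\beta$ and $Q$. For each $\kappa$, Prop.~\ref{prop:kato} with an exponent in $(b',\beta)$ and \eqref{eq:RM} give $\|P_N\mathcal D^\kappa P_N\|\le N^{-2b'}$, outside an event whose probability decays faster than any power of $N$. A union bound and \eqref{eq:duh} extend this, up to a constant, to all $\kappa\in[N^{-p},1]$, for any fixed $p$. If $p$ is large, \eqref{eq:rate} extends it to all $\kappa\le N^{-p}$ outside probability $O(N^{-Q})$. By \eqref{eq:conv}, $\sup_N\sup_\kappa N^{b'}a_N(\kappa)$ has all moments.

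Summing over $N$ and $L$ now gives \eqref{eq:smooth} for all $\kappa>0$. For $F$ we use Minkowski's inequality, and for $G$ we use duality and \eqref{eq:RM}. The case $\kappa=0$ follows from (i) by weak lower semicontinuity.
\end{proof}

\subsection{The Euler and SQG Equations}
\begin{proof}[Proof of Thm.~\ref{thm:main}]
Fix a realisation for which Thm.~\ref{thm:lin} holds for all $b<\beta$. Write $\mathcal N(\omega)=\dv(u\omega)$.

\textbf{Step 1.} Let $\|v\|_E,\|v'\|_E\le A$. Put $w=v-v'$ and $K=1+\|v\|_{H^b}+\|v'\|_{H^b}$. We claim that there is $\lambda<1$ such that for every $\eta>0$,
\begin{equation}\label{eq:N}
\|\mathcal N(v)-\mathcal N(v')\|_{H^{-b}}\le\eta\|w\|_{H^b}+C_{\eta,A}K^\lambda\|w\| .
\end{equation}
For Euler, multiplication maps $H^1\times H^{1/2}$ into $H^{1-b}$. The left side is then $\lesssim_A\|w\|_{H^{1/2}}+\|v\|_{H^{1/2}}\|w\|$, and interpolation gives \eqref{eq:N} with $\lambda=\frac1{2b}$.

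For SQG, let $\mu=(1-b)/b$, take $p<\infty$ large, and put $1/r=\mu/2+(1-\mu)/p$. The fractional Leibniz rule, Sobolev embedding and the inequality $\|v\|_{H^{1-b,r}}\lesssim\|v\|_{L^p}^{1-\mu}\|v\|_{H^b}^\mu$ bound the left side by
\[
C_A\big(\|w\|_{H^{1/2}}+K^\mu\|w\|_{H^{2/r}}\big).
\]
With $\mu'=2/(rb)$, interpolation gives \eqref{eq:N} with $\lambda=\mu/(1-\mu')$. For large $p$, the condition $\mu+\mu'<1$ follows from $2b^2>1$.

\textbf{Step 2.} Let $w$ be the difference of two mild solutions bounded by $A$ in $E$. Let $\Upsilon$ be the distance between their data in $L^2\times L^1_tL^2$. Apply \eqref{eq:smooth} to the sources restricted to $[0,t]$, and use \eqref{eq:N} with $\eta=1/(2\Xi)$. This gives
\[
\sup_{r\le t}\|w_r\|^2+\int_0^t\|w_r\|_{H^b}^2\dd r\le C\Big(\Upsilon^2+\int_0^tK_r^{2\lambda}\|w_r\|^2\dd r\Big),
\]
with $C$ depending on $A$ and $\Xi$. Take one of the solutions to be zero. Since $\lambda<1$ and $\|w_r\|\le A$, we obtain a bound in $L^2_tH^b$ that depends only on $A$, $\Xi$ and the size of the data. Gr\"onwall's lemma then gives uniqueness and the Lipschitz estimate.

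\textbf{Step 3.} We prove a closure property. Let $b<b'<\beta$. Suppose that operators $U^n_{s,t}$ satisfy \eqref{eq:smooth} for $b'$ with a common constant, and converge weakly to $U_{s,t}$, uniformly in $s,t$. Let $\omega^n\in L^2_tH^{b'}$ be corresponding mild solutions, bounded in $L^\infty_tE$, whose data converge in $L^2\times L^1_tL^2$. We claim that $\omega^n$ converges in $L^2_tH^b\cap C_tH^{-1}$ to a mild solution for $U$.

By Step 2, $\omega^n$ is bounded in $L^2_tH^{b'}$. So $\mathcal N(\omega^n)$ is bounded in $L^2_tH^{-b}$. By \eqref{eq:smooth} for $b'$, cutting the data and $\mathcal N(\omega^n)$ at a large frequency changes the mild formula by a small amount in $L^\infty_tL^2$, uniformly in $n$. After this cut, each Fourier coefficient of $\omega^n$ involves finitely many matrix elements of $U^n$, and these are equicontinuous. So $\omega^n$ is precompact in $C_tH^{-1}$, and by interpolation in $L^2_tH^b$.

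Along a convergent subsequence, \eqref{eq:N} and H\"older's inequality show that $\mathcal N(\omega^n)\to\mathcal N(\omega)$ in $L^2_tH^{-b}$. The same cut lets us pass to the limit in the mild formula. By uniqueness, the whole sequence converges.

\textbf{Step 4.} Fix $\kappa>0$ and take smooth approximations of the noise and the data. The viscous equations then have global classical solutions. These satisfy $\|\omega_t\|_E\le\|\omega_0\|_E+\|f\|_{L^1_tE}$ and \eqref{eq:energy} with source $f$. Their propagators satisfy \eqref{eq:smooth} with a constant $C_\kappa$, by \eqref{eq:energy}. Step 3 produces $\omega^\kappa$, with the same bounds. A second application of Step 3, along any sequence $\kappa\to0$, produces $\omega^0$. This proves (i), (ii) and (iii). By uniqueness, the solutions do not depend on $b$.

\textbf{Step 5.} Let $H>1/2$ and let $\varphi$ be a real trigonometric polynomial. The weak formulation is
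\begin{equation}\label{eq:weak}
\ip{\omega_t-\omega_0}\varphi=\int_0^t\big(\ip{\omega_r}{u_r\cdot\nabla\varphi+\kappa\Delta\varphi}+\ip{f_r}\varphi\big)\dd r+\sum_N\int_0^t\ip{\omega_r}{P_N\mathrm dW_r\cdot\nabla\varphi}.
\end{equation}
For $\kappa>0$, the mild formula and \eqref{eq:smooth} give $\int\|\omega_{r+\rho}-U^\kappa_{r,r+\rho}\omega_r\|\dd r\lesssim\rho^{1/2}$. The same holds for the smooth approximations of Step 4. By Lem.~\ref{lem:visc} and Lem.~\ref{lem:young}, \eqref{eq:weak} passes from them to $\omega^\kappa$.

Fix a small $\eps$. By Fatou's lemma, $\Xi_{\kappa,\eps}$ is almost surely bounded along a random sequence $\kappa\to0$, which does not depend on the data. For large $N$, the $N$-th term of \eqref{eq:weak} involves only the projection $\tilde P_N\omega$ on $|k|\asymp N$. Split $\omega_r$ at frequency $N$ and use \eqref{eq:e} and \eqref{eq:energy}. Along the sequence,
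\[
\int\|\tilde P_N\omega_r\|\dd r\lesssim N^{-b},\qquad\int\|\tilde P_N(\omega_{r+\rho}-\omega_r)\|\dd r\lesssim\rho^{-\eps}\big(\rho^HN^{1-b}+\rho^{1/2}\big).
\]
Lem.~\ref{lem:young} with $\tau=N^{-1/H}$ bounds the $N$-th term by a multiple of $N^{1/H-1-\gamma-b+C\eps}$. For $b$ close to $\beta$ the exponent is close to $\frac1{2H}-1<0$. So the series converges absolutely and uniformly along the sequence. Each term converges as $\kappa\to0$, by (ii) and the uniform time regularity. This proves (iv).
\end{proof}

\appendix
\section{Proof of Prop.~\ref{prop:abs}}\label{app}
Write $\tilde U_{i,j}=\tilde U_{j-1}\cdots\tilde U_i$ and
\[
\Sigma_i=\sum_{j=i}^{n-1}\tilde U_{i,j}^*A\tilde U_{i,j},\qquad F_i=\E\Sigma_i .
\]
Then $\Tr F_i\le nr$, $F_n=0$ and $F_j=A+\E\tilde U_j^*F_{j+1}\tilde U_j$. We bound $F_i$, then $\Sigma_i$, and finally remove the damping $T$.

\medskip\noindent\textbf{Step 1.} We show that $\|F_i\|\lesssim_q(nr)^{1/q}$ for all $q\ge2$. The first half of the argument is a discrete form of the quantum Stroock--Varopoulos inequality, compare \cite{BDR}.

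Fix $j$. Put $F=F_{j+1}$, $\hat F=F_j$, $\tilde U=\tilde U_j$, $Y=Y_j$ and
\[
\mathcal C=F^{q/2}\tilde U-\tilde U\hat F^{q/2},\qquad\mathcal E=\E\|\mathcal C\|_2^2 .
\]
Let $(x_a,\lambda_a)$ and $(y_c,\mu_c)$ be orthonormal eigenbases and eigenvalues of $F$ and $\hat F$. Put $p_{ac}=\E|\ip{x_a}{\tilde Uy_c}|^2$. Convexity of $\lambda\mapsto\lambda^{q/2}$ gives
\[
\mathcal E=\sum_{a,c}p_{ac}(\lambda_a^{q/2}-\mu_c^{q/2})^2\le\sum_{a,c}p_{ac}\big(\lambda_a^q-q\mu_c^{q-1}\lambda_a+(q-1)\mu_c^q\big).
\]
Both $\tilde U\tilde U^*$ and $\tilde U^*\tilde U$ are at most $1-D$. Together with the recursion, this gives
\[
\sum_cp_{ac}\le1-\ip{Dx_a}{x_a},\qquad\sum_ap_{ac}\le1-\ip{Dy_c}{y_c},\qquad\sum_ap_{ac}\lambda_a=\mu_c-\ip{Ay_c}{y_c}.
\]
Therefore
\begin{equation}\label{eq:SV}
\mathcal E+\Tr D(F^q+\hat F^q)\le\Tr F^q-\Tr\hat F^q+q\Tr A\hat F^{q-1}.
\end{equation}

Next, $F^q\tilde U-\tilde U\hat F^q=F^{q/2}\mathcal C+\mathcal C\hat F^{q/2}$. Multiply by $Y^*$, take traces and expectations, and use \eqref{eq:hyp}:
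\begin{align*}
\tfrac12\Tr A\hat F^q-C_0\Tr D(F^q+\hat F^q)&\le\re\big(\Tr\hat F^q\E Y^*\tilde U-\Tr F^q\E\tilde UY^*\big)\\
&\le\mathcal E^{1/2}\big((C_0\Tr DF^q)^{1/2}+(\Tr A\hat F^q)^{1/2}\big).
\end{align*}
So the left side of \eqref{eq:SV} is at least $c\Tr A\hat F^q$, with $c=c(C_0)>0$. It follows that
\[
\Tr\hat F^q-\Tr F^q\le\Tr A(q\hat F^{q-1}-c\hat F^q)\le C_q\Tr A .
\]
Summing over $j$ gives $\Tr F_i^q\le C_qnr$.

\medskip\noindent\textbf{Step 2.} We show that $\|\max_i\|\Sigma_i\|\|_{L^q}\lesssim_{q,\eps}(nr)^\eps$. This is a matrix John--Nirenberg estimate, related to the matrix Carleson embedding of \cite{NPTV}. Fix $i$, let $\lambda=1+\max_j\|F_j\|$, and put
\[
a_j=\lambda^{-1}\tilde U_{i,j}^*A\tilde U_{i,j},\qquad\Phi_j=\lambda^{-1}\tilde U_{i,j}^*F_j\tilde U_{i,j}.
\]
Then $0\le a_j\le\Phi_j\le1$, $\Phi_n=0$ and $\E[\Phi_{j+1}|U_l,\,l<j]=\Phi_j-a_j$. These relations survive compression to a deterministic finite-dimensional subspace. Our bounds will not depend on the dimension, so we may work with matrices.

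For $z\in[0,1]$, define
\[
\Theta_j(z)=\sum_{l=i}^{j-1}\big(\log(1+z\Phi_l)-\log(1+z(\Phi_l-a_l))\big).
\]
Each summand is non-negative, because the logarithm is operator monotone. Lieb's theorem \cite[Thm.~6]{Li} states that $X\mapsto\Tr\exp(K+\log X)$ is concave on positive definite matrices, for every self-adjoint $K$. As in \cite{Tr}, it follows that $\Tr\exp(\Theta_j(z)+\log(1+z\Phi_j))$ is a supermartingale. With $\Theta=\Theta_n$, this gives
\[
\E e^{\|\Theta(z)\|}\le1+\E\Tr(e^{\Theta(z)}-1)\le1+\Tr\Phi_i\le1+nr .
\]

We have $\Theta(0)=0$, $\Theta'(0)=\Sigma_i/\lambda$ and $\|\Theta^{(m+1)}(z)\|\le2n\,m!$. Use the one-sided difference formula of order $m$ for $\Theta'(0)$, with step $z=n^{-1/m}/m$. It gives
\[
\lambda^{-1}\|\Sigma_i\|\lesssim_m1+n^{1/m}\sum_{l=1}^m\|\Theta(lz)\| .
\]
Taking $m$ large, and using Step 1 and a union bound over $i$ with high moments, proves the claim.

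\medskip\noindent\textbf{Step 3.} A sequence with $\theta_{j+1}=U_j\theta_j$ satisfies
\[
\theta_{j+1}=\tilde U_j\theta_j+f_j,\qquad f_j=D\theta_{j+1}+TU_jD\theta_j .
\]
Since $T^2\le1-D$, every $\phi$ satisfies
\[
\|D^{1/2}\phi\|^2+\|D^{1/2}U_j^*T\phi\|^2\le\|\phi\|^2-\|\tilde U_j^*\phi\|^2 .
\]
For a block $J=\{j_0,\dots,j_1-1\}$, let $v_J=\sum_{j\in J}\tilde U_{j+1,j_1}f_j$. By duality and telescoping,
\[
\|v_J\|^2\le\sum_{j\in J}\big(\ip{D\theta_j}{\theta_j}+\ip{D\theta_{j+1}}{\theta_{j+1}}\big).
\]
Now use dyadic blocks based at $i$, as in the Rademacher--Menshov argument. Each set $\{i,\dots,l-1\}$ is a union of at most $1+\log_2n$ such blocks. So $\theta_l$ is the sum of $\tilde U_{i,l}\theta_i$ and the corresponding vectors $\tilde U_{j_1,l}v_J$. Hence
\[
\sum_l\ip{A\theta_l}{\theta_l}\le(2+\log_2n)\max_j\|\Sigma_j\|\Big(\|\theta_i\|^2+\sum_J\|v_J\|^2\Big).
\]
Each index lies in at most $1+\log_2n$ blocks. The proposition follows with $\mathcal Z=2(2+\log_2n)^2\max_j\|\Sigma_j\|$. \qed

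\end{document}
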